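\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Pin}{\Psi_{\rm in}}
\newcommand{\Pout}{\Psi_{\rm out}}

\begin{document}
\title{On the Number of Central Configurations\\ in the Planar $4$-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we prove that for any four positive masses and any choice of the interior body there are at most four concave central configurations up to similarity. Together with the known counts of the collinear and the convex ones, this shows that the planar Newtonian four-body problem has at most $50$ central configurations. This is the sharp bound suggested by Sim\'o's computations of 1978; the previous bound was $8472$. The proof uses no computer assistance. It determines the direction of the fold bifurcations of concave central configurations and then applies continuation in the masses.
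\end{abstract}

\section{Introduction}

Consider $N$ positive masses $m_i$ at distinct points $q_i\in\mathbb R^2$, with mutual distances $r_{ij}$ and center of mass $q_c$. They form a {\it central configuration} if the Newtonian accelerations satisfy
\begin{equation}\label{cc}
\sum_{j\ne i}\frac{m_j(q_j-q_i)}{r_{ij}^3}=-\lambda(q_i-q_c)
\end{equation}
for all $i$ and some $\lambda>0$. Such configurations generate the rigidly rotating solutions of the $N$-body problem and govern its total collisions. They are counted up to translations, rotations and scalings.

Three bodies always have five central configurations, found by Euler and Lagrange. The Chazy-Wintner-Smale conjecture asserts that the number is finite for every $N$. Hampton and Moeckel (\cite{HM}) proved this for $N=4$, with the lower bound $32$ and the upper bound $8472$; see also \cite{AK}. Four equal masses have exactly $50$ central configurations by Albouy's classification (\cite{A95,A96}), and the numerical study of Sim\'o (\cite{Si}) indicates that no masses have more. Our aim is to prove this.

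A central configuration of four bodies is collinear, strictly convex, or {\it concave}, which means that one body is interior to the triangle of the others. There are $12$ collinear ones (\cite{Mo}). Sun, Xie and You (\cite{SXY}) proved by interval arithmetic that the convex one with a given cyclic order is unique when the masses lie in a certain box. They also recalled that the precise number of central configurations, or a better bound for it, remained to be found. Tomar (\cite{T}, Theorem A) has recently proved the uniqueness for all positive masses. Hence there are $6$ convex central configurations, mirror images included.

The concave case is of a different nature, because the number depends on the masses. Concave central configurations always exist (\cite{H}), but they can be degenerate and bifurcate. The first example, due to Palmore (\cite{P}, see also \cite{MS}), is the equilateral triangle of unit masses with the mass
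$$m_*=\frac{64\sqrt3+81}{249}=0.770\ldots$$
at its center. Counts and bifurcations have been obtained when one mass is zero (\cite{BL,FTZ}), when three masses are infinitesimal (\cite{CCLM}), and when some masses are equal (\cite{BLP,LX,RS}). The degenerate kites are described in \cite{SXY2}. Much of this work relies on computers. We treat all positive masses.

\begin{theorem}\label{main}
For positive masses $m=(m_0,m_1,m_2,m_3)$, let $n(m)$ be the number of concave central configurations with interior body $m_0$, mirror images being identified. Then
$$1\le n(m)\le4.$$
Moreover $n(m)\ge2$ unless $m$ is proportional to $(m_*,1,1,1)$, and $n(m)\in\{2,4\}$ when these configurations are all nondegenerate.
\end{theorem}

\begin{corollary}\label{fifty}
For any positive masses the planar Newtonian $4$-body problem has at most $50$ central configurations. It has at least $34$ unless the masses are proportional to a permutation of $(m_*,1,1,1)$. Both bounds are attained.
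\end{corollary}

\begin{remark}
\begin{itemize}
\item Theorem \ref{main} uses two earlier results: the finiteness theorem of \cite{HM} and the classification for equal masses. The preprint \cite{T} is needed only for the corollary.
\item The Morse indices are determined in \S 6.
\item The decimals in the proofs denote exact rational numbers.
\end{itemize}
\end{remark}

The idea of the proof is as follows. The concave central configurations are the critical points of a function of two variables, and the saddles of this function outnumber its extrema by two. So we must show that there is at most one extremum. We move the masses along a specific path on which the three outer masses become equal. The main point is that at every degenerate configuration met on the way, critical points are created and never destroyed. Each extremum therefore survives until it reaches the centered equilateral triangle, where only one branch arrives. Continuation in the masses is a standard tool in the subject (\cite{BL,T}); the new ingredient is the control of the direction of the folds.

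In \S 2 we set up the equations and state this control as Theorem \ref{fold}. Its two cases are proved in \S 3 and \S 4. We deduce Theorem \ref{main} in \S 5 and add some comments in \S 6.

\section{Equations for the Concave Central Configurations in the Planar 4-Body Problem}

\subsection{Dziobek's Equations}

Put the interior body at the origin and write $q_0=p_1q_1+p_2q_2+p_3q_3$, where $p$ lies in the open simplex $\Delta=\{p_k>0,\ \sum p_k=1\}$. Set $p_0=-1$. We scale the configuration so that $\lambda$ is the total mass. Then \eqref{cc} is equivalent to Dziobek's equations (\cite{D}; see also \cite{A95,AFS})
\begin{equation}\label{dz}
m_im_j(1-r_{ij}^{-3})=\sigma p_ip_j,\qquad 0\le i<j\le 3,\qquad\sigma>0.
\end{equation}
Unless other ranges are indicated, $\{i,j,k\}=\{1,2,3\}$ and sums run over $k=1,2,3$. Let $r_k=r_{0k}$ and $\ell_k=r_{ij}$, so that $r_k<1<\ell_k\le r_i+r_j<2$. Define the positive quantities
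\begin{align*}
a_k&=r_k^2,&w_k&=r_k^{-3}-1,&\alpha_k&=\tfrac23(1-r_k^3),&g_k&=a_k\alpha_k,&A_k&=p_kg_k,\\
b_k&=\ell_k^2,&v_k&=1-\ell_k^{-3},&\beta_k&=\tfrac23(\ell_k^3-1),&f_k&=b_k\beta_k,&\Gamma_k&=p_ip_jf_k,
\end{align*}
and $A=\sum A_k$, $\Gamma=\sum\Gamma_k$. Note that $v_k<\frac78$ and $\beta_k<\frac{14}3$. By \eqref{dz},
\begin{equation}\label{vw}
v_kw_k\ \hbox{ and }\ m_kw_k/p_k\ \hbox{ do not depend on }k.
\end{equation}
From $\sum p_kq_k=0$ we get
\begin{gather}
p_jb_k+p_kb_j=t+a_i,\qquad t:=\sum p_ka_k=\sum p_ip_jb_k,\label{row}\\
b_k(p_j-p_i)=a_i-a_j+p_k(b_i-b_j),\label{dif}\\
a_i=p_j^2b_k+p_k^2b_j+p_jp_k(b_j+b_k-b_i),\label{ai}\\
p_k^2a_k+p_ip_jb_k=(1-p_k)(p_ia_i+p_ja_j).\label{cs}
\end{gather}
By \eqref{vw} and \eqref{dif}, the $a_k$ and the $b_k$ are ordered in the same way, and the $p_k$ in the opposite way. Equalities occur simultaneously, and $p_i=p_j$ implies $m_i=m_j$.

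We also regard $w,\alpha,g$ as functions of $a$, and $v,\beta,f$ as functions of $b$. Then
$$g'=\tfrac52\alpha-1\in(-1,\tfrac23),\qquad f'=1+\tfrac52\beta .$$
The function $g$ is concave. Its maximum is less than $0.2172$ and is attained at $a_*=0.4^{2/3}<0.543$. Along a curve $vw={\rm const}$ we have $da=-g\,d\log w$ and $db=-f\,d\log w$.

For $p\in\Delta$ and $\sigma>0$ such that all the brackets below are positive, let
$$G(\sigma,p;m)=-3\sum_{0\le i<j\le3}m_im_j\Big(1-\frac{\sigma p_ip_j}{m_im_j}\Big)^{1/3},\qquad s_{ij}=\Big(1-\frac{\sigma p_ip_j}{m_im_j}\Big)^{-2/3}.$$
The derivative $\partial_\sigma G=\sum_{0\le i<j\le3} p_ip_js_{ij}$ increases from a negative value to $+\infty$, and $\partial_\sigma^2G>0$. Thus $G_m(p)=\min_\sigma G(\sigma,p;m)$ is analytic in $(p,m)$.

\begin{lemma}\label{crit}
The critical points of $G_m$ correspond bijectively to the configurations counted by $n(m)$. They stay in a compact subset of $\Delta$ when $m$ stays in a compact set of positive masses.
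\end{lemma}
\begin{proof}
We have $dG=\sum_{0\le i<j\le3}s_{ij}\,d(\sigma p_ip_j)$. Hence $dG=0$ if and only if $a_k=s_{0k}$ and $b_k=s_{ij}$ satisfy \eqref{row}. So a central configuration gives a critical point.

Conversely, at a critical point \eqref{vw}--\eqref{dif} hold. Label so that $p_1\ge p_2\ge p_3$. By \eqref{dif}, $p_1(b_3-b_2)\le b_1(p_2-p_3)$, so $b_3<b_1+b_2$. Thus the $b_k$ are the squared sides of a triangle. By \eqref{row}, the point with barycentric coordinates $p$ has squared distances $a_k$ to the vertices, and \eqref{dz} holds.

With the same labeling, $r_2>\frac12$ and $r_1\le4p_2$. So $w_2<7$, and \eqref{vw} gives $r_1w_1\le28m_2/m_1$. Hence $r_1$ and $p_2$ are bounded away from zero and $\sigma$ is bounded. If $p_3\to0$, then $r_3,\ell_1,\ell_2\to1$. In the limit $q_0,q_1,q_2$ would be three distinct collinear points on a circle centered at $q_3$, which is impossible.
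\end{proof}

\subsection{Second and Third Variations}

At a critical point, describe a tangent vector by $c=\dot\sigma/\sigma$ and $u_k=\dot p_k/p_k$, where $\sum p_ku_k=0$. Put
\begin{gather*}
z_0=\tfrac c2,\qquad z_k=u_k+\tfrac c2,\qquad y_k=z_0+z_k,\qquad \eta_k=z_i+z_j,\qquad \xi=\sum p_ku_kq_k,\\
\nu_k=A_ky_k,\qquad\mu_k=\Gamma_k\eta_k,\qquad\nu=\nu_1+\nu_2+\nu_3,\qquad\mu_{12}=\mu_1+\mu_2 .
\end{gather*}
The curve $\sigma(1+\varepsilon z_0)^2$, $p_k(1+\varepsilon z_k)/(1+\varepsilon z_0)$ has this tangent vector. It multiplies each of the six products $\sigma p_ip_j$ by $(1+\varepsilon z_i)(1+\varepsilon z_j)$. The second and third derivatives of $G$ along it are $\sigma Q$ and $\sigma\Psi$, where
\begin{gather}
Q=\sum A_ky_k^2+\sum\Gamma_k\eta_k^2-2|\xi|^2,\qquad\Psi=\Pin+\Pout,\label{Q}\\
\Pin=-\tfrac52\sum\nu_k\alpha_ky_k^2+3c\sum\nu_kz_k,\qquad
\Pout=\tfrac52\sum\mu_k\beta_k\eta_k^2+6\sum\mu_kz_iz_j.\nonumber
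\end{gather}
Its first derivative $\dot G$ depends on the masses according to
\begin{equation}\label{mass}
m_0\,\partial_{m_0}\dot G=-\sigma\nu,\qquad m_k\,\partial_{m_k}\dot G=-\sigma(\nu_k+\mu_i+\mu_j).
\end{equation}

The Hessian of $G_m$ is $\sigma\min_cQ$. Let $\Omega_k=g_k+p_if_j+p_jf_i$ and $\psi_k=f_k+b_k$. Using $|\xi|^2=-\sum b_k\dot p_i\dot p_j$ and $2\dot p_i\dot p_j=\dot p_k^2-\dot p_i^2-\dot p_j^2$, we find
$$\min_cQ=\sum e_kp_ku_k^2,\qquad e_k=\Omega_k+p_k(\psi_k-\psi_i-\psi_j)-\frac{p_k(\Omega_k-\Omega_i)(\Omega_k-\Omega_j)}{A+\Gamma}.$$
Since $\sum p_k\Omega_k=A+2\Gamma$, subtraction and \eqref{dif} give
\begin{equation}\label{ee}
\begin{split}
e_i-e_j={}&(a_i-a_j)+(b_i-b_j)+\vartheta_k(g_i-g_j)\\
&+\chi_k(f_i-f_j)+(1+\vartheta_k)f_k(p_j-p_i),
\end{split}
\end{equation}
where
$$\vartheta_k=\frac{\Omega_k-\Gamma}{A+\Gamma}>-1,\qquad
\chi_k=1-p_k-\vartheta_kp_k=\frac{(1-p_k)(A_i+A_j)-p_kA_k+\Gamma_k}{A+\Gamma}.$$

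\subsection{The Fold Theorem}

We call a critical point {\it positive} or {\it negative} if the Hessian of $G_m$ is positive or negative semidefinite. As $\Delta$ has dimension two, every degenerate critical point is of one of these types. We call a positive point {\it ordered} if $p_1\ge p_2\ge p_3$, and a negative point {\it ordered} if $p_1\le p_2\le p_3$.

\begin{theorem}\label{fold}
The following hold at any ordered positive or negative critical point.

{\rm(i)} The ratios of $m_1,m_2,m_3$ are bounded by an absolute constant.

{\rm(ii)} If $a_i>a_j$, then $e_i>e_j$.

{\rm(iii)} If the point is degenerate and $p_1\ne p_2$, then the kernel of $Q$ is spanned by a vector with $u_2\ge u_3>0$. For this vector
$$\Psi>0,\qquad\nu_3+\mu_{12}>0,\qquad\mu_1-\nu_1>0.$$
\end{theorem}

The first assertion of (iii) follows from (ii). Let $e_k'=e_k$ in the positive case and $e_k'=-e_k$ in the negative case. Then $e_1'<e_2'\le e_3'$, and semidefiniteness on $\{u_3=0\}$ forces $e_2'>0$. On the kernel $e_k'u_k$ is independent of $k$, which gives the assertion.

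We collect the formulas needed for the rest of (iii). With $\theta_k=p_k\,q_k\cdot\xi$, the kernel of $Q$ is given by
\begin{equation}\label{ker}
\nu+\mu_{12}+\mu_3=0,\qquad\nu_k+\mu_i+\mu_j=2\theta_k-p_k\nu.
\end{equation}
Eliminating $u_1$ from the definitions, we have
\begin{align}
2\theta_3&=p_2p_3u_2(a_2-a_1+b_2-b_1)+p_3^2u_3(b_2+a_3-a_1),\label{th}\\
\nu&=cA+\nu',\qquad\nu':=p_2u_2(g_2-g_1)+p_3u_3(g_3-g_1),\label{nu}\\
\mu_{12}&=p_2p_3(f_1-f_2)\eta_1+p_3f_2\big((1-2p_3)u_3+(1-p_3)c\big),\label{mu}\\
p_1\eta_3&=p_1c+(p_1-p_2)u_2-p_3u_3.\label{eta}
\end{align}
In both cases we shall first prove that $y_3>0$ and $\eta_3\le0$. Together with $u_2\ge u_3>0$, this yields the sign pattern
\begin{equation}\label{sign}
y_2\ge y_3>0>y_1,\qquad Z:=-z_1\ge z_2\ge z_3>0,\qquad\eta_1>0\ge\eta_3\ge\eta_2 .
\end{equation}
In particular $\mu_1-\nu_1>0$, and
\begin{equation}\label{out}
\Pout=\tfrac52\sum\mu_k\beta_k\eta_k^2+6z_3(\mu_1z_2+|\mu_2|Z)+6|\mu_3|Zz_2 .
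\end{equation}

\section{Positive Critical Points}

In this section $Q\ge0$ and $p_1\ge p_2\ge p_3$. Thus $a_k,b_k,\beta_k,f_k,\Gamma_k$ increase with $k$, and $\alpha_k$ decreases. Write $g_+=\max g_k$.

\subsection{A Priori Estimates}

\begin{lemma}\label{pos}
{\rm(a)} $\alpha_1<\frac12<\beta_1$. Moreover $b_1>1.45$, $w_1<2.05\,w_3$, $a_3<1.4\,a_1$ and $g_+\le\min\{1.1\,g_1,\ 0.55\,a_1\}$.

{\rm(b)} $\Gamma_1\ge\frac38p_1a_1$, $\ p_3>0.105$ and $p_3b_1\ge g_+$.

{\rm(c)} $p_3(a_2-a_1+b_2-b_1)+(1-p_3)(g_2-g_1)\ge\frac12b_3(p_1-p_2)$.
\end{lemma}
\begin{proof}
The numbers $\kappa_k=p_ip_jb_k/t$ increase with $k$ and have sum $1$. By \eqref{row}, $p_k(t+a_k)=t(1-\kappa_k)$. Write
$$\kappa=\kappa_1=\tfrac13-\epsilon,\qquad \hat a=p_1a_1/t=1-p_1-\kappa.$$
We have $a_1\le t$, $\ 4\kappa t\le(1-p_1)^2b_1$ and $(1-\kappa)t\ge p_1(1-p_1)b_1$. Therefore
\begin{equation}\label{range}
\frac{1-\kappa}2\le p_1\le\frac{1-\kappa}{1+3\kappa},\qquad\hat a\ge\kappa.
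\end{equation}
Test $Q$ with $u=(1-p_1,-p_1,-p_1)$ and $\eta_2=\eta_3=h$. Then $\xi=p_1q_1$, and we obtain
\begin{equation}\label{test}
2p_1\hat a\le\alpha_1\big(\hat a(1-\hat a)+(\kappa-h)^2\big)+\kappa\beta_1(1-h)^2+(1-\kappa)\beta_3h^2 .
\end{equation}
For $h=\kappa$ the last two terms add up to $\kappa(1-\kappa)\tilde\beta$, where $\tilde\beta=\beta_1+\kappa(\beta_3-\beta_1)$. We claim that
\begin{equation}\label{bt}
\tilde\beta\le\beta_1+\tfrac94(\beta_1+\tfrac23)\epsilon.
\end{equation}
For $\kappa\le\frac1{20}$ this follows from $\beta_3<\frac{14}3$. Otherwise we show that $\kappa(\varrho-1)\le\frac94\epsilon$ for $\varrho=(b_3/b_1)^{3/2}$, using
$$\frac{b_3}{b_1}=\frac{\kappa_3p_3}{\kappa p_1}\le\frac{\kappa_3(1-\kappa_3)}{\kappa(1-\kappa)}.$$
If $\kappa\ge\frac14$, then $\kappa_3\le1-2\kappa\le\frac12$. So $b_3/b_1\le1+\frac92\epsilon$ and $\varrho-1\le\frac{27}4\epsilon(1+\frac98\epsilon)$, which suffices. If $\frac1{20}\le\kappa\le\frac14$, then $\kappa\varrho\le\frac18\kappa^{-1/2}(1-\kappa)^{-3/2}$. This convex function lies below $\kappa+\frac94\epsilon$ at both ends of the interval. So \eqref{bt} holds.

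(a) Take $h=\kappa$ in \eqref{test}, divide by $2p_1\hat a$ and use \eqref{range}. This gives
$$4+6\epsilon\le(4-3\epsilon)\alpha_1+(2-3\epsilon)^2\tilde\beta\le4\alpha_1+(4-9\epsilon)\tilde\beta\le4\alpha_1+4\beta_1+6\epsilon.$$
Hence $\alpha_1+\beta_1\ge1$, that is, $\ell_1^3\ge\frac32+r_1^3$. By \eqref{row},
\begin{equation}\label{b1}
b_1\le2a_3/(1-p_3)\le3a_3.
\end{equation}
Since also $\ell_3\le2r_3$, we get
$$\frac{w_1(w_1+3)}{3w_1+5}\le v_1w_1=v_3w_3\le\frac{w_3(7-w_3)}8,\qquad w_3\le\frac{3\sqrt3}{\ell_1^3}-1.$$
If $w_1\ge3.4$, the left end of the first chain exceeds $1.43$, while $w_3<2.47$ and the right end is below $1.4$. If $3\le w_1\le3.4$, the left end exceeds $1.28$, while $w_3<2.01$ and the right end is below $1.26$. Thus $w_1<3$, and $\alpha_1<\frac12<\beta_1$.

It follows that $b_1>1.45$, $a_1>0.396$ and $v_1>\frac37$. Hence $w_1/w_3=v_3/v_1<2.05$ and $a_3/a_1<1.4$. Finally, either $a_1\ge a_*$ and $g_+=g_1$, or $g_1>0.198$.

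(b) We have $\Gamma_1/(p_1a_1)=\kappa\beta_1/\hat a$, and $\tilde\beta\le\beta_1(1+\frac{21}4\epsilon)$ by \eqref{bt}. So \eqref{test} with $h=0$ and with $h=\kappa$, together with \eqref{range} and $\alpha_1<\frac12$, gives
$$\frac{\Gamma_1}{p_1a_1}\ge\frac34-\frac74\kappa=\frac16+\frac74\epsilon,\qquad
\frac{\Gamma_1}{p_1a_1}\ge\frac{1+\frac{15}4\epsilon}{(2+3\epsilon)(1+\frac{21}4\epsilon)}.$$
The first bound exceeds $\frac38$ for $\epsilon\ge0.12$, and the second does for $\epsilon\le0.12$. From $2p_2b_1\le t+a_3\le2.4\,t$ we get $\kappa\le1.2\,p_3$, so that
$$p_3b_1\beta_1\ge(0.75-2.1\,p_3)a_1.$$
If $p_3\le0.105$, this and \eqref{b1} give $\beta_1>1.6$, whereas \eqref{b1} and $a_3<1$ give $\beta_1<1.57$. So $p_3>0.105$.

The inequality $p_3b_1\ge g_+$ is clear for $p_3\ge0.15$. For $p_3\le0.15$ we have $\ell_1^3\le3.61\,r_3^3$. Then
$$\alpha_1\beta_1=\tfrac49v_3w_3r_1^3\ell_1^3\le\tfrac49\cdot\tfrac78\cdot3.61\,r_3^3(1-r_3^3)<0.36,$$
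and $p_3b_1\ge0.435\,g_1/0.36>g_+$.

(c) By \eqref{dif}, it suffices to show that
$$p_3f/g\ge3-4p_3-5(1-p_3)\alpha$$
along the curve $vw=v_1w_1$ for $a\ge a_1$. On this curve $f\alpha/a=\frac49vw\,b^{5/2}a^{1/2}$ increases with $a$, hence so does $f/a$. By (b), $p_3f/g\ge3/(8\alpha)$. Finally
$$\frac3{8\alpha}+5(1-p_3)\alpha\ge\sqrt{7.5(1-p_3)}\ge3-4p_3\quad\hbox{for }0.105\le p_3\le\tfrac13.$$
\end{proof}

Part (i) of Theorem \ref{fold} follows from the lemma and \eqref{vw}. For (ii), the test vector with $h=0$, taken for the index $k$, gives
$$\Gamma_k+p_k^2A_k+(1-p_k)^2(A_i+A_j)\ge2p_k^2a_k.$$
Hence $\chi_k\ge0$, and $\vartheta_k\le(1-p_k)/p_k<9$. If $a_i>a_j$, then $b_i-b_j\ge3.3(a_i-a_j)$ because $f/g>3.3$. Also $f_k(p_j-p_i)\ge\frac12(a_i-a_j)$ by \eqref{dif}. So \eqref{ee} gives
$$e_i-e_j\ge(a_i-a_j)\big(4.3-|\vartheta_k|+\tfrac12(1+\vartheta_k)\big)>0.$$

\subsection{The Signs of the Kernel Vector}

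Take the kernel vector of (iii). Since $g_k-g_1\le a_k-a_1$, \eqref{th} gives $2\theta_3-p_3\nu'\ge p_3^2b_2u_3$. By \eqref{ker} and $p_3b_2\ge g_3$,
\begin{equation}\label{m12}
\nu_3+\mu_{12}\ge p_3(p_3b_2u_3-cA),\qquad\mu_{12}\ge-cp_3(g_3+A).
\end{equation}
If $c<0$, then $\mu_{12}>0$. Hence $\eta_1>0$, because $\eta_2<\eta_1$. Now \eqref{mu} gives $(1-p_3)|c|<(1-2p_3)u_3$. Thus $y_3>0$ for either sign of $c$, and
\begin{equation}\label{cneg}
|c|\le2(1-2p_3)z_3\le1.58\,z_3\qquad\hbox{if }c<0.
\end{equation}

Next, $-\mu_3=2\theta_3+(1-p_3)\nu-\nu_3$ by \eqref{ker}. With Lemma \ref{pos}(c) this gives
\begin{align*}
-\mu_3\ge{}&\tfrac12p_2b_3(p_1-p_2)u_2+p_3u_3\big(p_3b_2-(1-p_3)g_1-p_3g_3\big)\\
&+c\big((1-p_3)(A_1+A_2)-p_3A_3\big).
\end{align*}
For $c\ge0$ all three terms are nonnegative, the last one by \eqref{cs}. So $\eta_3\le0$.

Suppose that $c<0$ and $\eta_3>0$. By \eqref{eta}, $(p_1-p_2)u_2>p_3u_3+p_1|c|$. Each $g_k$ has a negative coefficient in the bound above, so we may replace it by $g_+$:
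$$-\mu_3\ge p_3u_3\big(\tfrac12p_2b_3+p_3b_2-g_+\big)+|c|\big(\tfrac12p_1p_2b_3-(1-2p_3)g_+\big).$$
By \eqref{row}, $p_2b_3+p_3b_2\ge2a_1$. So the first bracket is at least $a_1-g_+/2$, and $p_2b_3\ge2a_1p_2/(1-p_1)$. Since $u_3\ge|c|$ and $g_+\le0.55\,a_1$,
$$\frac{-\mu_3}{a_1|c|}\ge1.825\,p_3+\frac{p_1p_2}{1-p_1}-0.55 .$$
For fixed $p_3$ the right side is concave in $p_1\in[\frac{1-p_3}2,1-2p_3]$. Its end values are $0.325\,p_3+2p_3^2/(1+p_3)-0.05$ and $0.825\,p_3-0.05$. Both are positive for $p_3>0.105$, which contradicts $\eta_3>0$.

This proves \eqref{sign}. By \eqref{eta}, $c\le p_3u_3/p_1\le u_3$. So \eqref{m12} gives $\nu_3+\mu_{12}\ge p_3^2u_3(b_2-3A)>0$.

\subsection{The Cubic Form}

{\bf The outer part.} We claim that $\Pout>0$, and that
\begin{equation}\label{outpos}
\Pout\ge6z_3(\mu_1z_2+|\mu_2|Z)\qquad\hbox{if }c\le0.
\end{equation}
We have $\mu_k\beta_k\eta_k^2=\varphi_k\mu_k^3$, where $\varphi_k=\beta_k/\Gamma_k^2$ decreases with $k$. If $\nu\le0$, then $\mu_1\ge|\mu_2|+|\mu_3|$. The first sum in \eqref{out} is then nonnegative, and the claim follows.

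Let $\nu>0$. For $\{k,l\}=\{2,3\}$, using $r_1^3>\frac14$, \eqref{dif} and \eqref{cs}, we get
$$g_k-g_1\le(\alpha_k-\tfrac14)(a_k-a_1)\le\tfrac12\alpha_kb_l(p_1-p_k)\le\frac{A(p_1-p_k)}{2p_1p_k}.$$
So $\nu'\le AE/2$ with $E=\sum u_k(1-p_k/p_1)\ge0$, and therefore $c>-E/2$. By \eqref{eta}, $z_2-|\eta_3|\ge E+\frac32c\ge0$. As $Z=z_2+|\eta_3|$ and $\beta_3<\frac{14}3$, it follows that $\frac52\beta_3\eta_3^2\le6Zz_2$. Thus the two terms of \eqref{out} that contain $\mu_3$ have a nonnegative sum. By convexity,
$$\varphi_1\mu_1^3+\varphi_2\mu_2^3\ge3\beta_2\eta_2^2\,\mu_{12}.$$
For $c\le0$ this is nonnegative by \eqref{m12}. For $c>0$, \eqref{m12} gives
$$\tfrac{15}2\beta_2\eta_2^2\mu_{12}\ge-\tfrac{15}2\,c\,|\mu_2\eta_2|\,\frac{g_3+A}{p_1b_2}\ge-7c|\mu_2|Z\ge-6z_3|\mu_2|Z,$$
because $z_3\ge\frac32c$. The claim is proved.

\medskip
{\bf The inner part for $c\ge0$.} The function $g\alpha$ decreases where $\alpha<\frac12$. Hence
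$$\Pin\ge-\tfrac52g_2\alpha_2\sum p_ky_k^3+3c(\min g_k)\sum p_ky_kz_k.$$
Let $V=\sum p_ku_k^2$. Since $|u_1|\ge u_2+c$,
$$\sum p_ku_k^3=\sum_{k=2,3}p_ku_k(u_k^2-u_1^2)\le-cV.$$
So $\sum p_ky_k^3\le2cV+c^3=2c\sum p_ky_kz_k$. Therefore $\Pin\ge0$, provided that $5g_2\alpha_2\le3g_k$ for all $k$.

For $k=1,2$ this follows from $g_2\alpha_2\le g_k\alpha_k$. Consider $k=3$. If $w_2\le2$, then
$$\frac{g_2\alpha_2}{g_3}\le\frac{\alpha_2^2}{\alpha_3}\le\frac{2w_2(w_2+2.05)}{3(1+w_2)^2}\le\frac35.$$
If $w_2\ge2$, then $0.97<w_3<3$. So $g_3>0.198$, which suffices.

\medskip
{\bf The inner part for $c<0$.} Now $y_2\le|y_1|-|c|$ and $Z=|y_1|-|c|/2$. Also $p_2y_2+p_3y_3=p_1|y_1|-|c|\le p_1Z$. Therefore
\begin{gather*}
-\sum\nu_k\alpha_ky_k^2\ge A_1\alpha_1|y_1|(y_1^2-y_2^2)\ge2A_1\alpha_1|y_1||c|Z,\\
\sum\nu_kz_k\le A_1Z(|y_1|+1.1\,z_2).
\end{gather*}
By \eqref{cneg}, $|y_1|\le Z+0.8\,z_2$. Since $\alpha_1<\frac12$, we obtain
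$$\Pin\ge-p_1a_1|c|Z\alpha_1\big((3-5\alpha_1)|y_1|+3.3\,z_2\big)\ge-1.58\,p_1a_1z_3Z(0.45\,Z+1.85\,z_2).$$
By \eqref{outpos} and $\Gamma_2\ge\Gamma_1\ge\frac38p_1a_1$, we have $\Pout\ge\frac94p_1a_1z_3(Z^2-Zz_2+2z_2^2)$. Hence
$$\Psi\ge p_1a_1z_3\,(1.539\,Z^2-5.173\,Zz_2+4.5\,z_2^2)>0,$$
because the discriminant is negative. This proves Theorem \ref{fold} for positive points.

\section{Negative Critical Points}

In this section $\min_cQ\le0$ for all $u$, and $p_1\le p_2\le p_3$. Thus $a_k,b_k,\beta_k,f_k,\Gamma_k$ decrease with $k$, and $\alpha_k$ increases. We write $\delta a=a_1-a_2$, and likewise $\delta b,\delta f,\delta g$. Put
$$D=p_2-p_1,\quad\rho=\frac{p_2}{p_1},\quad d=\frac D{1-p_3},\quad H=\frac{2p_1p_2}{p_1+p_2}=\frac{(1-p_3)(1-d^2)}2,$$
and $\epsilon_k=b_k-1\le\beta_k\le f_k$. By \eqref{dif}, $\delta a+p_3\delta b=b_3D$.

Test $Q$ with $\dot p=(-1,1,0)$. Then $|\xi|^2=b_3$ and $y_2-y_1=\eta_1-\eta_2=2/H$. Drop the terms with $k=3$ in \eqref{Q} and apply the Cauchy-Schwarz inequality to each remaining pair. This gives
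\begin{equation}\label{T}
g_H+p_3f_H\le b_3H,\qquad g_H=\frac{1+\rho}{\rho/g_1+1/g_2},\quad f_H=\frac{1+\rho}{1/f_1+\rho/f_2}.
\end{equation}
With $g_-=\min\{g_1,g_2\}$ it follows that
\begin{equation}\label{T2}
g_-+p_3f_2\le b_3H,\qquad0\le(p_3-H)f_2\le H-g_- .
\end{equation}
Let $S=p_2^2+p_2p_3+p_3^2$. From \eqref{ai} and $\ell_1\le2r_2$,
\begin{equation}\label{as}
a_1\le b_2S,\quad a_2\ge\max\{b_1/4,\ p_1^2+p_1p_3+p_3^2\},\quad a_3\ge\tfrac34(1-p_3)^2.
\end{equation}
Finally let $L(a)=\min\{0.2099,g(a)\}$ for $a\le a_*$, and $L(a)=0.2099$ for $a\ge a_*$. This function is concave and nondecreasing. Its slope is below $0.46$ for $a\ge\frac14$, and $g\ge L$ on $[0,2^{-2/3}]$.

\subsection{A Priori Estimates}

\begin{lemma}\label{neg}
{\rm(a)} Either $g_1>g_2$ or $r_1^3\le\frac12$. Moreover $\frac13\le\alpha_2\le\frac7{12}$, $\ \delta g\ge-\delta a/6$, $\ r_1g_1\ge r_2g_2$, $\ g_-\ge L(a_2)\ge\frac7{48}$ and $g_2,g_3\le1.04\,g_-$.

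{\rm(b)} $d<0.69$, $p_1>0.08$, $p_3<0.6$, $b_2<1.6$ and $g_-\ge b_2/8$. If $p_3\ge\frac12$, then $g_3>f_2(p_3-p_2)$.

{\rm(c)} $\ell_1\beta_1\ge\rho\,\ell_2\beta_2$ and $p_3\beta_2\le\frac58p_1$.

{\rm(d)} $\delta b\le1$, $\ \beta_1<1.3$, $\ \alpha_1\ge\frac54p_1(1-p_1/2)$ and $p_1a_1\le p_2a_2$.
\end{lemma}
\begin{proof}
(a) We have $p_3\ge(1-p_1)/2$ and $p_1\le1/(1+2\rho)$. Thus
$$1-S=p_1(2-p_1)+p_2p_3\ge p_1\frac{\rho^2+4\rho+1}{1+2\rho}.$$
Since $13\rho^3-35\rho^2+15\rho+13>0$ for $\rho\ge1$, this gives $H\le0.52(1-S)$.

Suppose that $g_1\le g_2$ and $r_1^3>\frac12$. Then $g_1\ge0.567(1-a_1)$, because $g(a)/(1-a)$ increases. Also $3p_3^2\ge S\ge a_1/b_2$ and $\ell_2\beta_2\ge\epsilon_2+\frac23\epsilon_2^2$. So \eqref{T2} gives
$$0.567(1-a_1)+\sqrt{a_1/3}\,(\epsilon_2+\tfrac23\epsilon_2^2)\le b_2H\le0.52(1-a_1+\epsilon_2).$$
The difference between the left and right ends is concave in $a_1$. For every $\epsilon_2>0$ it is positive at $a_1=2^{-2/3}$ and at $a_1=1$. This contradiction proves the alternative. The other assertions follow from it and from $a_2\ge\frac14$, since $g_1>g_2$ implies $a_2<a_*$.

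(b) By \eqref{T2}, $H\ge g_-\ge\frac7{48}$. From $p_2\le p_3$ we get $H\le(1-d^2)/(3+d)$. So $d<0.69$, and $p_1=H/(1+d)>0.08$. If $p_3\ge0.6$, then $a_2>0.41$ by \eqref{as}, and $g_->0.2\ge H$, which is impossible.

As $H\le\frac13\le p_3$, \eqref{T2} gives $\beta_2\le1-3g_-/b_2$. Also $g_-\ge L(b_2/4)$. Thus $\beta_2\le1$ yields $g_-\ge b_2/9$. This in turn yields $\beta_2\le\frac23$, $b_2<1.6$ and $g_-\ge b_2/8$. For $p_3\ge\frac12$, \eqref{as} and \eqref{T2} give
$$g_3\ge0.459(1-p_3)^2>\tfrac12(1-p_3)-\tfrac7{48}\ge H-g_-\ge f_2(p_3-p_2).$$

(c) Suppose that $\rho'=\ell_1\beta_1/(\ell_2\beta_2)<\rho$, and write $\rho=e^{2x}$. Then $d=\tanh x$ and $D/H=\sinh2x$. So \eqref{T} reads
\begin{equation}\label{sec}
(g_H+p_3f_H)\sinh2x\le\delta a+p_3\delta b .
\end{equation}
The function $\sqrt b\,\beta$ is convex in $b$, with derivative $(1+2\beta)/\sqrt b$. Hence $\delta b\le f_2(\rho'-1)/(1+2\beta_2)$. As $f_1\ge\rho'f_2$,
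$$\frac{\delta b}{f_H}\le\frac{(\rho'-1)(\rho+1/\rho')}{(1+\rho)(1+2\beta_2)}\le\frac{1+d^2}{1+2\beta_2}\sinh2x .$$

Next, $w_2/w_1=v_1/v_2<\rho$. Write $g_2/g_1=e^{2x'}$. Since $d\log g/d\log w=1-\frac52\alpha$, part (a) gives $-\frac23x\le x'\le\frac16x$. The inequality $\sinh\frac32y\ge\frac32\sinh y$ for $y\ge0$ gives $w_2-w_1\ge\frac32(a_1a_2)^{-5/4}\delta a$. Therefore $\delta a\le2\sqrt{g_1g_2}\,\sinh x$. Using $\cosh\frac76x\le(\cosh x)^{49/36}$, we get
$$\frac{\delta a}{g_H\sinh2x}\le\frac{\cosh(x+x')}{\cosh^2x}\le(1-d^2)^{23/72}\le1-0.31\,d^2 .$$
Insert both bounds in \eqref{sec}. Since $f_H\le2f_2/(1+d)$, $\ f_2\le\beta_2(1+2\beta_2)$ and $\beta_2(d^2-2\beta_2)\le d^4/8$, we find
$$0.045\,d^2<0.31\,g_Hd^2\le p_3f_H\frac{d^2-2\beta_2}{1+2\beta_2}\le\frac{0.15\,d^4}{1+d}<0.043\,d^2.$$
This contradiction shows that $\rho'\ge\rho$.

Now $f_1\ge\rho f_2$. So \eqref{T}, $g_-\ge b_2/8$ and $1/p_1\ge1+2\rho$ give
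$$\frac{p_3\beta_2}{p_1}\le\Big(\frac{2\rho}{1+\rho}-\frac{1+2\rho}8\Big)\frac{\rho^2+1}{\rho(\rho+1)}
=\frac58-\frac{(\rho-1)\big(2(\rho-1)^3+\rho+1\big)}{8\rho(\rho+1)^2}.$$

(d) With $x=p_1/p_3$, part (c) gives $b_3\le b_2\le1+\frac58x$. Hence $\delta b\le b_2(1-x)\le1$ and $b_1\le b_2(2-x)\le2.025$, so $\beta_1<1.3$. Since $S\le(1-p_1)^2-p_1p_3$ and $p_3\ge(1-p_1)/2$,
$$a_1\le b_2S\le(1+\tfrac14p_1)(1-\tfrac32p_1)\le1-\tfrac54p_1.$$
The bound for $\alpha_1=\int_{a_1}^1\sqrt a\,da$ follows. Finally, $t\le a_1$ and \eqref{row} give $t\le p_3b_2$. So
$$p_2a_2-p_1a_1=p_3(p_2b_1-p_1b_2)-tD\ge0.$$
\end{proof}

By the lemma, $p_k>0.08$ and $0.12\le a_k\le0.9$. Part (i) of Theorem \ref{fold} follows from \eqref{vw}.

For (ii) it suffices to treat $(i,j,k)=(1,2,3)$ and $(2,3,1)$ in \eqref{ee}. In both cases $-\frac16\le(g_i-g_j)/(a_i-a_j)\le\frac23$. So the sum of the first and third terms is positive if $\vartheta_k<6$ or $g_i\ge g_j$.

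For $k=3$ we have $\vartheta_3\le1/p_3\le3$. From $A_3\le1.56(A_1+A_2)$ and $p_3<0.6$ we get $\chi_3>-0.21$. Also $\delta f\le4.25\,\delta b$, so $\delta b+\chi_3\delta f\ge0$.

For $k=1$ we have $\chi_1\ge0$ by \eqref{cs}. If $g_2<g_3$, then $a_2>a_*$, so $g_1=g_-\ge0.2099$ and $p_1\ge H/2>0.1$. Hence
$$\Omega_1-\Gamma\le g_1+\Big(\frac2{3p_1}-1\Big)\Gamma<6(A+\Gamma),$$
that is, $\vartheta_1<6$. This proves (ii).

\subsection{The Signs of the Kernel Vector}

Put $\gamma=1.1\,p_3$ and $\kappa=1+0.1\,p_3$. The sign of $y_3$ depends on the following two inequalities.

\begin{lemma}\label{XR}
We have $X\ge p_3\delta a$ and $R+p_2p_3\delta a>0$, where
\begin{align*}
X&=p_3(\delta a+\delta b)+(1+\gamma)f_3D-\gamma p_3\delta f,\\
R&=\kappa g_1+\gamma p_3^2f_2+(1+\gamma)p_2(1-p_2)f_3-p_3^2(b_2+a_3-a_1).
\end{align*}
\end{lemma}
\begin{proof}
By \eqref{ai} and $p_3\delta b\le b_3D$,
$$a_1\ge a^\circ:=p_1p_2+p_2p_3+p_3^2\ge\max\{p_2,\ \tfrac14(1+3p_3^2)\}\ge\tfrac13 .$$

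{\it The bound for $X$.} Write $\delta f=(1+\frac52\tilde\beta)\delta b$, where $\tilde\beta$ is the mean of $\beta$ over $[b_2,b_1]$. Since $f_3D\ge\epsilon_3p_3\delta b$, it suffices to show that
\begin{equation}\label{goal}
p_3\tilde\beta\le\tfrac4{11}-0.4\,p_3+(\tfrac4{11}+0.4\,p_3)\epsilon_3 .
\end{equation}
We use $\beta'=\sqrt b\le(1+b)/2$, $\ \epsilon_2^2\le f_2-\beta_2$ and $\delta b\le1$ to get
$$\tilde\beta\le\beta_2+\tfrac12\delta b+\tfrac14\epsilon_2\delta b+\tfrac1{12}(\delta b)^2\le f_2+0.6\,\delta b.$$
By \eqref{T2}, $p_3\tilde\beta\le(1+\epsilon_3)(H+0.6D)-g_--0.6\,\delta a$. Here $H+0.6D\le0.68(1-p_3)\le\frac4{11}+0.4\,p_3$, and $g_-+0.6\,\delta a\ge L(a_1)\ge L(a^\circ)$. So \eqref{goal} reduces to
$$H+0.6D+0.4\,p_3-\tfrac4{11}\le L(a^\circ).$$
If $p_2\ge0.4$, use $H\le(9p_1+p_2)/8$ and $p_1\le1-2p_2$. The left side is then at most $0.1614+0.075\,p_2<0.199<L(0.4)$. If $p_2\le0.4$, use $H\le0.98\,p_1+0.18\,p_2$. The left side is then at most $0.0364+0.38\,x$ with $x=\max\{p_2,\frac13\}$. This is less than $L(x)$ at $x=\frac13$ and $x=0.4$, hence also in between.

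{\it The bound for $R$.} By \eqref{dif},
$$b_2+a_3-a_1=2p_1+p_2+2(1-p_3)\epsilon_2+p_2\delta b-p_2\epsilon_3.$$
Put $M=p_3^2(2p_1+p_2)+p_2p_3D$. Substituting $p_3\delta b=b_3D-\delta a$, we get
$$p_3^2(b_2+a_3-a_1)\le M+2p_3^2(1-p_3)f_2-p_2p_3\delta a.$$
Let $C=p_3(2-3.1\,p_3)\in(0,\frac13)$. We have $p_3f_2\le H-g_-+H\epsilon_3$ and $CH\le p_2(1-p_2)$. Hence
$$R+p_2p_3\delta a\ge\kappa g_1+Cg_-+2p_2p_3\delta a-(M+CH).$$
Note that $2p_2p_3\ge\frac29+\frac13D$ and $\kappa+C=(1-p_3)(1+3.1\,p_3)<1.36$. We claim that
$$\kappa g_1+Cg_-+2p_2p_3\delta a\ge(\kappa+C)L(a^\circ).$$
If $r_1^3\le\frac12$, this follows from $g_1\ge L(a_1)$ and $g_-\ge L(a_1)-0.46\,\delta a$. If $r_1^3>\frac12$, then $\frac14\le a_2<a_*$, and $g_1>g_2\ge0.2099-0.17\,\delta a$ by the concavity of $g$. In this case $\delta a>0.08$ and $D>0.05$, so $2p_2p_3>0.17\cdot1.36$. The claim follows again.

On the other hand,
$$M+CH=p_3(1-p_3)\big(1+\tfrac12d(1-d)(1-2p_3)-0.05\,p_3(1-d^2)\big).$$
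So it remains to check that
$$(1+3.1\,p_3)L(a^\circ)-p_3>\tfrac18p_3\max\{1-2p_3,0\}.$$
The right side is at most $\frac1{64}$, and it vanishes for $p_3\ge\frac12$. For $a\ge\frac13$ we have $L(a)\ge\min\{0.2099,\ 0.097+0.247\,a\}$. So the left side is at least the smaller of
$$0.2099-0.34931\,p_3\qquad\hbox{and}\qquad0.158-0.5102\,p_3+0.185\,p_3^2+0.5735\,p_3^3.$$
The first is positive for $p_3<0.6$ and exceeds $0.035$ for $p_3\le\frac12$. The second exceeds $0.018$ for all $p_3>0$.
\end{proof}

Take the kernel vector of (iii), and suppose that $y_3\le0$. Then $c\le-u_3$ and $\eta_1\le u_2$. By \eqref{nu}--\eqref{eta},
\begin{align*}
-\nu&=g_1u_3+p_2(u_2-u_3)\delta g-Ay_3,\\
-\mu_{12}&\ge p_3^2f_2u_3-p_2p_3u_2\delta f,\\
-\mu_3&\ge p_2f_3\big(Du_2+(1-p_2)u_3\big).
\end{align*}
The equations \eqref{ker} imply $0=\nu_3-(1+\gamma)\mu_3-\kappa\nu-\gamma\mu_{12}-2\theta_3$. Inserting \eqref{th} and the three relations above, we obtain
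$$0\ge(\kappa A-A_3)|y_3|+p_2(u_2-u_3)(X+\kappa\delta g)+u_3(R+p_2X).$$
The right side is positive by Lemma \ref{XR} and $\delta g\ge-\delta a/6$. Hence $y_3>0$.

Suppose next that $\eta_3>0$, that is, $p_1c>Du_2+p_3u_3$. Then $c>u_3$, so $\mu_{12}>0$ by \eqref{mu}, and $\nu<0$. But $A/p_1\ge g_1$, and
$$AD/p_1\ge\alpha_1p_2b_3D\ge p_2\alpha_1\delta a\ge p_2\delta g.$$
So $\nu>0$ by \eqref{nu}, a contradiction. This proves \eqref{sign}.

By \eqref{mu},
$$\nu_3+\mu_{12}=p_3\big(g_3-(2p_3-1)f_2\big)y_3+p_3\big(p_2\eta_1\delta f+p_3f_2c\big).$$
The first term is positive by Lemma \ref{neg}(b). Suppose the second is negative. Then $c<0$, and $\delta f\ge f_2D/p_1$ gives $p_2\eta_1D<p_1p_3|c|\le|c|/8$. Hence $p_2y_2\delta a\le|c|/4$, and
$$\nu_3+\mu_{12}=-\nu_1-\nu_2-\mu_3\ge g_1|c|+p_2y_2\delta g\ge(g_1-\tfrac1{24})|c|>0.$$
So $\nu_3+\mu_{12}>0$ in all cases.

\subsection{The Cubic Form}

{\bf The outer part.} We have $p_1Z=p_2z_2+p_3z_3-c/2$ and $-c/2<z_3$. Thus $Z\le(2-p_1)z_2/p_1$. Also $\beta_3\le\frac54p_1/(1-p_1)$ by Lemma \ref{neg}(c). Since $|\eta_3|=Z-z_2$ and $p_1>0.08$,
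$$\frac{5\beta_3\eta_3^2}{2Zz_2}\le\frac{25(1-p_1)}{2(2-p_1)}\le6 .$$
So the two terms of \eqref{out} that contain $\mu_3$ have a nonnegative sum.

Put $V=|\eta_2|=Z-z_3$ and $W=\rho\eta_1$. By Lemma \ref{neg}(c), $\Gamma_1\ge\rho^2\Gamma_2$ and $\Gamma_1\beta_1\ge\rho^3\Gamma_2\beta_2$. Hence
\begin{gather*}
\Pout/\Gamma_2\ge-\tfrac52\beta_2(V^3-W^3)+6z_3(VZ+\rho^2\eta_1z_2),\\
p_1(V-W)=(2p_3-1)z_3-c/2.
\end{gather*}
If $V\le W$, then $\Pout>0$. Let $V>W$. Then $\beta_2(V-W)\le\frac54z_3$. As $z_3\le W/(2\rho)$,
$$VZ+\rho^2\eta_1z_2\ge V^2+W^2-(\rho-1)Wz_3\ge V^2+\frac{W^2}{1+d}\ge V^2+\tfrac7{12}W^2.$$
Therefore
$$\Pout\ge\Gamma_2z_3\big(6V^2+\tfrac72W^2-\tfrac{25}8(V^2+VW+W^2)\big)>0.$$
For $c\ge0$ we have the better bound $\beta_2(V-W)\le\frac5{24}z_3$. The term $6z_3VZ$ alone then absorbs the negative part, and so
\begin{equation}\label{outneg}
\Pout\ge6\Gamma_2\rho^2\eta_1z_2z_3\ge6p_2p_3f_2\,y_2^2u_3\qquad\hbox{if }c\ge0.
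\end{equation}

\medskip
{\bf The inner part for $c\le0$.} Put $Y_k=p_k|y_k|$ and $x=(Y_2+Y_3)/Y_1$, so that $|c|=(1-x)Y_1$. We have $|\nu_k|\alpha_ky_k^2=F_kY_k^3$ with $F_k=(r_kg_k)^2/(p_ka_k)^2$. By Lemma \ref{neg}, $F_1\ge F_2$. Also $F_3Y_3^3\le3F_2Y_2^2Y_3$, since $y_3\le y_2$, $\alpha_3\le2\alpha_2$ and $g_3\le1.04\,g_2$. Hence
$$-\sum\nu_k\alpha_ky_k^2\ge F_1Y_1^3(1-x^3).$$
Moreover $\sum\nu_kz_k=\sum A_ky_k^2+|c|\nu/2$, and $g_2,g_3\le1.04\,g_1$. It follows that
$$\Pin\ge\frac{|c|g_1Y_1^2}{p_1}\Big(\frac{5\alpha_1}{2p_1}(1+x+x^2)-3(1+1.04\,x^2)+\tfrac32p_1(1-x)(1-1.04\,x)\Big).$$
Replace $\alpha_1/p_1$ by its lower bound $\frac54(1-p_1/2)$. The bracket becomes affine in $p_1$. At $p_1=0$ and at $p_1=\frac13$ it is a polynomial in $x$ with positive coefficients. So $\Pin\ge0$ and $\Psi>0$.

\medskip
{\bf The inner part for $c>0$.} Now $3c\sum\nu_kz_k>0$. We have $\nu_k\alpha_ky_k^2=\nu_k^3\alpha_k/A_k^2$, and $\alpha_1/A_1^2\ge\alpha_2/A_2^2$ by Lemma \ref{neg}(d). By convexity and $\alpha_3y_3^2\le2\alpha_2y_2^2$,
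$$\Pin\ge\tfrac52\alpha_2y_2^2\big(3(|\nu_1|-\nu_2)-2\nu_3\big)=\tfrac52\alpha_2y_2^2(\nu_3-3\nu).$$
From \eqref{mu}, \eqref{eta}, $f_3\le f_2$ and $\delta f\ge f_2D/p_1$ we get
$$\nu=-\mu_{12}-\mu_3\le p_3u_3f_2(p_3-p_2).$$
Also $\nu_3\ge p_3u_3g_3$. Next, $3f_2(p_3-p_2)-g_3\le4f_2p_2$. For $p_3\le\frac12$ this holds because $p_3\le2p_2$. For $p_3\ge\frac12$ it follows from Lemma \ref{neg}(b) and $p_3\le3p_2$. Since $\alpha_2\le\frac7{12}$, we conclude that
$$\Pin\ge-\tfrac{35}6\,p_2p_3f_2\,y_2^2u_3.$$
With \eqref{outneg} this gives $\Psi>0$. The proof of Theorem \ref{fold} is complete.

\section{Proof of the Theorem \ref{main}}

By Lemma \ref{crit} we must count the critical points of $G_m$. They are finite in number by \cite{HM}. By an {\it extremum} we mean a nondegenerate local minimum or maximum of $G_m$.

\medskip
{\bf Step 1: Degenerate points.} The center of $\Delta$ is critical exactly when $m_1=m_2=m_3$. There $b_k=3a_k$, $e_k=a_k(\alpha_k+\beta_k-1)$ and $m_0/m_k=3v_k/w_k$. So the center is degenerate exactly when $m_0=m_*m_k$, and we then call it the Palmore point. If the Hessian of $G_m$ vanishes, then all $e_k=0$. By Theorem \ref{fold}(ii), every degenerate point other than the Palmore point therefore has corank one.

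For a nonzero kernel vector the four derivatives \eqref{mass} cannot all vanish. Otherwise \eqref{ker} would give $\xi=0$, hence $u=0$ and $c=0$. So $(p,m)\mapsto\nabla G_m(p)$ has zero as a regular value. Call $m$ {\it generic} if all critical points of $G_m$ are nondegenerate, $m_1,m_2,m_3$ are distinct, and $m_0\ne m_*m_k$ for all $k$. By Sard's theorem, generic masses are dense.

Given $m$, choose a direction $\dot m$ in which the derivative of $\dot G$ is nonzero for the kernel vector at every point of corank one. Near such a point, the Lyapunov-Schmidt reduction writes the critical points for $m+\tau\dot m$ as a curve $\tau=T(\varepsilon)$. Here $T$ is analytic and not constant, and $T(0)=0$. Consequently:

\smallskip
$(*)$ {\it Let $p$ be a critical point other than the Palmore point. For small $\tau>0$, the masses $m+\tau\dot m$ and $m-\tau\dot m$ have together exactly two critical points near $p$, both nondegenerate. The local degree of $\nabla G_m$ at $p$ is $-1$, $0$ or $1$. If it is not $-1$, one of these two points is an extremum.}
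\smallskip

At the Palmore point the local degree is congruent to $1$ modulo $3$. To see this, change $m_0$ slightly. The center becomes an extremum, and the other nearby critical points come in cyclic orbits of three.

\medskip
{\bf Step 2: For generic $m$ there is at most one extremum.} Take an extremum and label the outer bodies so that it is ordered. Its coordinates $p_k$ are distinct, because the $m_k$ are. We use two motions of the masses:
$${\rm(I)}\quad m_3\mapsto e^{\tau}m_3,\qquad\qquad{\rm(II)}\quad(m_0,m_1)\mapsto e^{-\tau}(m_0,m_1).$$
By \eqref{mass} and \eqref{ker}, along a kernel vector $\partial_\tau\dot G$ equals $-\sigma(\nu_3+\mu_{12})$ for (I) and $-\sigma(\mu_1-\nu_1)$ for (II).

Suppose that at $\tau=\tau_0$ there is an ordered degenerate point with $p_1\ne p_2$. By Theorem \ref{fold}(iii), the reduced equation near it is
$$\tfrac12\sigma\Psi\varepsilon^2-K(\tau-\tau_0)+o(\varepsilon^2+|\tau-\tau_0|)=0,\qquad\Psi>0,\quad K>0.$$
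It has no small solution with $\tau<\tau_0$. So no branch of critical points accumulates at such a point as $\tau$ increases to $\tau_0$.

Follow the extremum under (I) for as long as it remains nondegenerate with distinct coordinates. Its type and its ordering do not change. By Theorem \ref{fold}(i) the maximal interval $[0,\tau_0)$ is bounded. By Lemma \ref{crit} the branch has an accumulation point at $\tau_0$, which is ordered and of the same type. At this point $p_1\ne p_2$, since $m_1\ne m_2$. Hence it is nondegenerate, and the branch extends through it. By maximality $p_2=p_3$ there. Thus $e^{\tau_0}m_3=m_2$, and in particular $m_3<m_2$.

From this point follow the branch under (II), for as long as it remains nondegenerate with $p_1\ne p_2$. By symmetry and uniqueness of the continuation, $p_2=p_3$ along it. The same argument shows that it accumulates in finite time at the center of $\Delta$. Thus $m_1>m_2$, and the final masses are proportional to $(m_0/m_1,1,1,1)$. As $m_0\ne m_*m_1$, the center is nondegenerate for these masses.

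We have shown that the labeling is the one with $m_1>m_2>m_3$. So the path of masses depends only on $m$. Along this path, every extremum is joined to the same nondegenerate end point by a branch of nondegenerate critical points. By the implicit function theorem there is at most one such branch.

\medskip
{\bf Step 3: The degree is $-2$.} By Lemma \ref{crit}, the sum of the local degrees of $\nabla G_m$ does not depend on $m$. For four equal masses, Albouy (\cite{A95,A96}) proved that there are exactly two concave shapes: the centered equilateral triangle, and one non-equilateral isosceles triangle with a body on its axis. So $G_m$ has four critical points. The center is an extremum, since $m_*\ne1$. By $(*)$ and Step 2, each of the other three has local degree $-1$. The sum is therefore $-2$.

\medskip
{\bf Step 4: Counting.} For generic $m$, Steps 2 and 3 leave two possibilities: two saddles, or three saddles and one extremum. By perturbation, the same holds whenever all critical points are nondegenerate.

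Let $m$ be arbitrary. Approximate $m+\tau\dot m$ and $m-\tau\dot m$ by generic masses $m^+$ and $m^-$. Each critical point of $G_m$ gives rise to at least two critical points of $G_{m^+}$ and $G_{m^-}$ taken together. This follows from $(*)$, or from the nonzero local degree at the Palmore point. Hence
$$2n(m)\le n(m^+)+n(m^-)\le8.$$
Since the degree is $-2$, we have $n(m)\ge1$. By $(*)$, $n(m)\ge2$ when the Palmore point is absent. Theorem \ref{main} is proven.

\begin{proof}[Proof of Corollary \ref{fifty}]
There are $12$ collinear and $6$ convex central configurations (\cite{Mo,T}). Each of the four bodies can be the interior one, and each concave shape has two orientations. So the total is $18+2(n_0+n_1+n_2+n_3)$, where $n_l$ is the number in Theorem \ref{main} with the body $l$ inside. The two bounds follow.

Equal masses give $50$. For the masses $(1,K,K^2,K^3)$ with $K$ large, Theorem \ref{fold}(i) shows that all critical points are nondegenerate saddles, whichever body is inside. Then every $n_l=2$, and the total is $34$.
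\end{proof}

\section{Conclusions and Remarks}

We have used the Hessian of $G_m$ in place of the Hessian of the potential. Let us check that they carry the same information. Equivalent reductions to a $2\times2$ matrix appear in \cite{Sa,T}.

Our normalized central configurations are the critical points of $\sum_{i<j} m_im_j(r_{ij}^{-1}+\frac12r_{ij}^2)$. For the six pairs $0\le i<j\le3$, let $\pi_{ij}$ be the corresponding number $A_k$ or $\Gamma_k$, and set $u_0=0$. Given a variation $\dot q$, let $n_{ij}=p_ip_j\dot s_{ij}$ and $\Lambda=\sum_{i=0}^3p_i\dot q_i$. Modulo rigid motions, the variations correspond to the vectors $n$ with $\sum n_{ij}=0$. The Hessian equals
$$\frac\sigma2\Big(\sum_{i<j}\frac{n_{ij}^2}{\pi_{ij}}-2|\Lambda|^2\Big),\qquad\hbox{and}\qquad\sum_{i<j}n_{ij}(u_i+u_j)=-2\,\xi\cdot\Lambda .$$
So the Morse index is the number of singular values greater than $1$ of the map $n\mapsto\sqrt2\,\Lambda$, for the norm $(\sum n_{ij}^2/\pi_{ij})^{1/2}$. The adjoint map sends $\xi$ to a vector of squared norm $|\xi|^2+\frac12\min_cQ$. Hence the two Hessians have the same nullity, and the Morse index of the configuration is the number of positive eigenvalues of the Hessian of $G_m$.

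The proof in \S 5 therefore gives the indices as well. Suppose that the concave central configurations with $m_0$ inside are nondegenerate. Then either there are two, both of index $1$, or there are four, three of which have index $1$. In the latter case the fourth is a local minimum if $m_0<m_*\max\{m_1,m_2,m_3\}$, and it has index $2$ if the reverse inequality holds.

Some questions remain. We have not described explicitly the set of masses with $n(m)=4$, nor how the four sets belonging to the four interior bodies intersect. This would give the total number for every mass vector. Our estimates also use the Newtonian exponent, and it would be interesting to know for which homogeneous potentials the bound $50$ persists.

\end{document}
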